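\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\renewcommand{\wr}{\mathop{\mathrm{wr}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\loss}{loss}
\newcommand{\F}{\mathcal F}

\begin{document}
\title[Edge-stabilisers of locally-transitive graphs]{The largest order and the composition factors of edge-stabilisers in locally-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite edge-stabiliser in a locally semiprimitive graph with valencies $2\leq k\leq d$ has order at most $(k-1)!\,((d-1)!)^k$, for all but finitely many pairs $(k,d)$. This value is attained for every $k$ and $d$.

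For arbitrary transitive local groups $L_1$ and $L_2$, we also determine the simple groups that occur with unbounded multiplicity as composition factors of edge-stabilisers. They are the composition factors of the point-stabilisers of the intransitive normal subgroups of $L_1$ and $L_2$.
\end{abstract}

\maketitle

\section{Introduction}
Graphs are assumed to be simple, connected and locally finite, and logarithms are to base $2$. Suppose that $G$ is a group of automorphisms of a graph $\Gamma$. For a vertex $x$, we write $G_x^{\Gamma(x)}$ for the group induced by the stabiliser $G_x$ on the neighbours of $x$, and $G_x^{[r]}$ for the pointwise stabiliser of the ball of radius $r$ about $x$.

Throughout, $L_1$ and $L_2$ are transitive permutation groups of finite degrees $d_1,d_2\geq2$. As in~\cite{MSV}, the pair $(\Gamma,G)$ is \emph{locally $[L_1,L_2]$} if every $G_x^{\Gamma(x)}$ is transitive and there is an edge $\{u,v\}$ such that $G_u^{\Gamma(u)}$ and $G_v^{\Gamma(v)}$ are permutation isomorphic to $L_1$ and $L_2$. The letters $u$ and $v$ always refer to such an edge. We allow $\Gamma$ to be infinite, but \emph{we always assume that $G_{uv}=G_u\cap G_v$ is finite}. If $|G_{uv}|$ is bounded over all finite locally $[L_1,L_2]$ pairs, then $[L_1,L_2]$ is called \emph{locally-restrictive}.

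Goldschmidt~\cite{Goldschmidt} found the sharp bound $|G_{uv}|\leq128$ for $d_1=d_2=3$, and the Goldschmidt--Sims Conjecture predicts that every pair of primitive groups is locally-restrictive. A transitive group is \emph{semiprimitive} if all of its intransitive normal subgroups are semiregular. The main theorem of Morgan, Spiga and Verret~\cite{MSV} says that both members of a locally-restrictive pair are semiprimitive, and they ask whether the converse holds.

When one of the degrees is $2$, their question is the Poto\v{c}nik--Spiga--Verret Conjecture~\cite{PSV}, which contains the Weiss Conjecture~\cite{Weiss}. Published work on these conjectures covers $2$-transitive groups (by Trofimov and Weiss, see~\cite{PSV}), primitive groups of affine type~\cite{SpigaAffine} and several other families~\cite{GM1,GM2,Morgan}. For a general semiprimitive pair, the closest earlier result is Spiga's Thompson--Wielandt theorem~\cite{SpigaTW}, which extends work of van Bon~\cite{vanBon}. It shows that one of $G_u^{[2]}$ and $G_v^{[2]}$ is a $p$-group, but does not bound its order.

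Our main result gives the best possible bound for all but finitely many pairs of valencies.

\begin{theorem}\label{theo:sharp}
There is an absolute constant $d_0$ with the following property. Let $L_1$ and $L_2$ be semiprimitive of degrees $k$ and $d$, where $2\leq k\leq d$ and $d\geq d_0$. If $(\Gamma,G)$ is locally $[L_1,L_2]$, then
\[
|G_{uv}|\leq (k-1)!\,((d-1)!)^k,
\]
and equality implies that $G_u$ or $G_v$ is isomorphic to $\Sym(d-1)\wr\Sym(k)$.
\end{theorem}

The bound is attained for every $k$ and $d$: take $G=\Sym(d)\wr\Sym(k)$ acting on the incidence graph of the points and axis-parallel lines of $\{1,\ldots,d\}^k$. Some lower bound on $d$ is needed, since the formula gives $16$ when $k=d=3$.

The case $k=2$, applied to barycentric subdivisions, shows that $|G_x|\leq d!\,(d-1)!$ when $G$ is vertex-transitive and locally semiprimitive of valency $d\geq d_0$. The most delicate case is that of a fixed $k\geq3$ and large $d$, where even a bound of the form $2^{O(d\log d)}$ on the $p$-group above would not suffice. We deduce Theorem~\ref{theo:sharp} from the following dichotomy, which holds for all valencies.

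\begin{theorem}\label{theo:gap}
There is an absolute constant $c$ such that, if $L_1$ and $L_2$ are semiprimitive and $(\Gamma,G)$ is locally $[L_1,L_2]$, then some $x\in\{u,v\}$ satisfies $G_x^{[2]}=1$ or $|G_x^{[1]}|\leq c^{d_1d_2}$.
\end{theorem}

Our method also applies to groups that are not semiprimitive. In that case $|G_{uv}|$ is unbounded by~\cite{MSV}, and we can say exactly which composition factors are responsible.

\begin{definition}
For a finite transitive permutation group $L$, let $\mathcal S(L)$ be the class of simple groups that are composition factors of a point-stabiliser $K_\omega$ of some intransitive normal subgroup $K$ of $L$.
\end{definition}

\begin{theorem}\label{theo:factors}
Let $T$ be a finite simple group, abelian or not, and let $d=\max\{d_1,d_2\}$.
\begin{enumerate}
\item If $T\in\mathcal S(L_1)\cup\mathcal S(L_2)$, then the multiplicity of $T$ as a composition factor of $G_{uv}$ is unbounded over the finite locally $[L_1,L_2]$ pairs.
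\item Otherwise, for every locally $[L_1,L_2]$ pair and every vertex $x$, the group $T$ is not a composition factor of $G_x^{[137d^5]}$. In particular, its multiplicity in $G_{uv}$ is bounded in terms of $d$.
\end{enumerate}
\end{theorem}

Since $\mathcal S(L)$ is empty exactly when $L$ is semiprimitive, Theorem~\ref{theo:factors} contains both the theorem of Morgan, Spiga and Verret and its converse. It also decides boundedness one prime at a time, a problem considered for arc-transitive graphs in~\cite{PSV} under the name \emph{$p$-graph-restrictive}.

\begin{corollary}
Let $p$ be a prime. The Sylow $p$-subgroups of $G_{uv}$ have bounded order over the locally $[L_1,L_2]$ pairs if and only if $p\nmid|K_\omega|$ for every intransitive normal subgroup $K$ of $L_1$ or $L_2$. Moreover, $[L_1,L_2]$ is locally-restrictive if and only if $L_1$ and $L_2$ are semiprimitive.
\end{corollary}

All of our upper bounds come from Proposition~\ref{prop:main}. To prove it, we choose an optimal weighting of the elements of a $p$-group, and show that averaging over the vertex-stabilisers would improve it if the group were too large. Obtaining characteristic subgroups from an extremal problem is an old idea, familiar from the Thompson subgroup and from the work of Chermak and Delgado~\cite{CD}. The use of convexity to single out one filtration is modelled on Kempf~\cite{Kempf}. The construction for Theorem~\ref{theo:factors}(1) is a variant of those in~\cite{MSV,PSV}.

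The Classification of Finite Simple Groups is used only in Lemma~\ref{lem:small}, so Theorem~\ref{theo:factors} does not depend on it. We have not determined the exceptional pairs $(k,d)$ in Theorem~\ref{theo:sharp}, and we do not claim that the radius in Theorem~\ref{theo:factors} is optimal.

\section{Weights on finite $p$-groups}\label{sec:weights}
Let $P$ be a finite $p$-group. A \emph{chain} on $P$ is a family $F=(F_t)_{t\geq0}$ of normal subgroups of $P$ of the form
\[
F_t=\{1\}\cup\{x\neq1\mid w_F(x)\geq t\}
\]
for some function $w_F:P\setminus\{1\}\to[0,1]$. Thus $F_0=P$, and $F_t=1$ for $t>1$. For $0<\gamma\leq1$, put
\[
F[\gamma]=\bigcup_{t>1-\gamma}F_t,\qquad
\vol(F)=\int_0^1\log|F_t|\,dt,\qquad
q(F)=\int_0^12t\log|F_t|\,dt.
\]
Given chains $F,F'$ and $0<\theta<1$, let $(F*_\theta F')_t$ be the product of the subgroups $F_a\cap F'_b$ over all $a,b\geq0$ with $(1-\theta)a+\theta b\geq t$.

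\begin{lemma}\label{lem:mix}
The family $E=F*_\theta F'$ is a chain, and
\begin{enumerate}
\item $\vol(E)=(1-\theta)\vol(F)+\theta\vol(F')$;
\item $q(E)\leq(1-\theta)q(F)+\theta q(F')$, with equality only if $F=F'$;
\item $E[(1-\theta)\gamma]\leq F[\gamma]$, $E[\theta\gamma]\leq F'[\gamma]$ and $E[\gamma]\leq F[\gamma]F'[\gamma]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $0=a_0<\cdots<a_m=1$ include all values of $w_F$ and $w_{F'}$, and let $a_{m+1}=2$. Put $X_{i,j}=F_{a_i}\cap F'_{a_j}$ and, for $i,j\leq m$, put
\[
\nu_{i,j}=\log|X_{i,j}:X_{i+1,j}X_{i,j+1}|.
\]
For a subset $U$ of $\{0,\ldots,m\}^2$ that is upward closed in the product order, let $X_U$ be the product of the $X_{i,j}$ with $(i,j)\in U$. We claim that
\begin{equation}\label{eq:upset}
\log|X_U|=\sum_{(i,j)\in U}\nu_{i,j}.
\end{equation}
Let $(i,j)$ be minimal in $U$ and let $U'=U\setminus\{(i,j)\}$. Then
\[
X_{i+1,j}X_{i,j+1}\leq X_{U'}\leq F_{a_{i+1}}F'_{a_{j+1}}.
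\]
If $yz\in X_{i,j}$ with $y\in F_{a_{i+1}}$ and $z\in F'_{a_{j+1}}$, then $y\in F'_{a_j}$ and $z\in F_{a_i}$. Hence $X_{i,j}\cap X_{U'}=X_{i+1,j}X_{i,j+1}$, and~\eqref{eq:upset} follows by induction on $|U|$.

Each of $F_t$, $F'_t$ and $E_t$ equals $X_U$ for $U=\{(i,j)\mid f(i,j)\geq t\}$, where $f(i,j)$ is $a_i$, $a_j$ and $(1-\theta)a_i+\theta a_j$, respectively. So $E$ is a chain and, in each of the three cases, \eqref{eq:upset} gives $\vol=\sum f(i,j)\nu_{i,j}$ and $q=\sum f(i,j)^2\nu_{i,j}$. This proves (1) and the inequality in (2). Equality forces $\nu_{i,j}=0$ for $i\neq j$, and then $|F_t|=|F_t\cap F'_t|=|F'_t|$ for all $t$.

For (3), note that $F_a\cap F'_b=1$ unless $a,b\leq1$. For such $a$ and $b$, the inequality $(1-\theta)a+\theta b>1-(1-\theta)\gamma$ implies $a>1-\gamma$. This gives the first inclusion, and the second is symmetric. The third holds because $(1-\theta)a+\theta b\leq\max\{a,b\}$.
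\end{proof}

Fix a real number $\lambda>0$, to be chosen in the next section.

\begin{definition}
A \emph{weighting} of $P$ is a pair $\F=(F,H)$ of chains on $P$ such that
\[
F_a\leq H_a\quad\text{and}\quad[F_a,H_b]\leq H_{a+b}\qquad\text{for all }a,b\geq0.
\]
We put $\vol(\F)=\lambda\vol(F)+\vol(H)$ and $q(\F)=q(F)+q(H)$. The supremum of $\vol(\F)$ over all weightings of $P$ is denoted by $\Psi(P)$.
\end{definition}

Taking $w_F=0$ and $w_H=1$ shows that $\Psi(P)\geq\log|P|$. Since $H_t=1$ for $t>1$, every weighting satisfies
\begin{equation}\label{eq:commute}
[F[\gamma],H_\gamma]=1\quad\text{and}\quad[F_\gamma,H[\gamma]]=1.
\end{equation}
Intersecting all terms with a subgroup $Q$ gives a weighting $\F|_Q$ of $Q$. Conversely, a weighting of $Q$ whose terms are all normal in $P$ \emph{extends} to $P$, with the same values of $\vol$ and $q$, by giving weight $0$ to the elements outside $Q$.

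If $\F$ and $\F'$ are weightings of $P$, then so is $\F*_\theta\F'=(F*_\theta F',H*_\theta H')$. Indeed, commutation distributes over products of normal subgroups, and
\[
[F_a\cap F'_{a'},H_b\cap H'_{b'}]\leq H_{a+b}\cap H'_{a'+b'}.
\]

\begin{lemma}\label{lem:average}
Let $(F^1,H^1),\ldots,(F^n,H^n)$ be weightings of $P$ of equal volume. There is a weighting $(F,H)$ of the same volume such that $F[\gamma/n]\leq\bigcap_sF^s[\gamma]$ and $H[\gamma/n]\leq\bigcap_sH^s[\gamma]$ whenever $0<\gamma\leq1$.
\end{lemma}
\begin{proof}
Use induction on $n$. Combine the weighting obtained from the first $n-1$ weightings with the last one by means of $*_{1/n}$, and apply Lemma~\ref{lem:mix}(1) and (3).
\end{proof}

\begin{lemma}\label{lem:unique}
Let $C,D\leq P$ and $0<\gamma\leq1$. Among the weightings $(F,H)$ with $F[\gamma]\leq C$ and $H[\gamma]\leq D$, exactly one maximises $\vol$ and, subject to this, minimises $q$. It is invariant under all automorphisms of $P$ that preserve $C$ and $D$.
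\end{lemma}
\begin{proof}
The pairs $(w_F,w_H)$ in question are defined by finitely many non-strict inequalities between continuous functions, and they include $(0,0)$. They therefore form a nonempty compact set, on which $\vol$ and $q$ are continuous. This gives existence. By Lemma~\ref{lem:mix}(3), the set is closed under $*_{1/2}$, so uniqueness follows from Lemma~\ref{lem:mix}(1) and (2). Invariance follows from uniqueness.
\end{proof}

For $C=D=P$, we call this the \emph{optimal} weighting of $P$. The next lemma records two ways of increasing volume.

\begin{lemma}\label{lem:improve}
Let $\F=(F,H)$ be a weighting of $P$ and let $0<\gamma\leq1$.
\begin{enumerate}
\item If $F[\gamma]\leq C\leq P$, then $\vol(\F)+\lambda\gamma\log|Z(P):Z(P)\cap C|\leq\Psi(P)$.
\item If $H[\gamma]=1$, then $\vol(\F)\leq(1-\gamma)\Psi(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), replace $F_t$ and $H_t$ by $F_tZ(P)$ and $H_tZ(P)$ for all $t\leq1$. The result is a weighting, and $|F_tZ(P):F_t|\geq|Z(P):Z(P)\cap C|$ for $t>1-\gamma$.

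In (2), we have $w_F\leq w_H\leq1-\gamma$. If $\gamma=1$ then $\vol(\F)=0$. Otherwise, dividing both functions by $1-\gamma$ gives a weighting of volume $\vol(\F)/(1-\gamma)$.
\end{proof}

\section{Normal sections of an edge-stabiliser}\label{sec:section}
Let $(\Gamma,G)$ be locally $[L_1,L_2]$ and put
\[
P_1=G_u,\quad P_2=G_v,\quad B=G_{uv},\quad K_1=G_u^{[1]},\quad K_2=G_v^{[1]}.
\]
As $\langle P_1,P_2\rangle$ is edge-transitive, the amalgam of $P_1$ and $P_2$ over $B$ is \emph{faithful}: no nontrivial subgroup of $B$ is normal in both $P_1$ and $P_2$. We call $Y\leq P_i$ \emph{transitive} if $P_i=BY$, that is, if its image in $L_i$ is transitive. From now on, $\{i,j\}=\{1,2\}$.

Let $X$ be a normal subgroup of $B$ such that $X\cap K_i\unlhd P_i$ for both $i$, and use bars for images in $B/X$. Then $P_i$ acts on $\overline{K_i}\cong K_i/(X\cap K_i)$, extending the action of $B$. A subgroup of $\overline B$ is called \emph{$P_i$-invariant} if it lies in $\overline{K_i}$ and is invariant under this action.

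Let $T$ be a finite simple group. If $T\cong\mathrm C_p$, let $S=O_p(\overline B)$. If $T$ is nonabelian, let $S$ be the product of the subnormal subgroups of $\overline B$ isomorphic to $T$; this product is direct. In both cases $Q_i=S\cap\overline{K_i}$ is characteristic in $\overline{K_i}$, and hence $P_i$-invariant. We assume the following throughout this section.

\begin{hypothesis}\label{hyp}\leavevmode
\begin{enumerate}
\item[(H1)] No nontrivial subgroup of $\overline B$ is both $P_1$-invariant and $P_2$-invariant.
\item[(H2)] If $R\unlhd B$, $\overline R\leq S$ and $\overline R\not\leq Q_i$, then $\langle R^{P_i}\rangle$ is transitive.
\end{enumerate}
\end{hypothesis}

Call a normal subgroup of $\overline B$ \emph{$i$-central} if it lies in $\overline{K_i}$ and is centralised by a transitive subgroup of $P_i$. Any normal subgroup of $\overline B$ contained in an $i$-central subgroup is $P_i$-invariant. Thus (H1) has the following consequence.

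\begin{lemma}\label{lem:central}
An $i$-central subgroup contains no nontrivial $P_j$-invariant subgroup, and it meets every $j$-central subgroup trivially.
\end{lemma}

The nonabelian case is handled by a standard Thompson--Wielandt argument; compare~\cite{vanBon,SpigaTW}.

\begin{lemma}\label{lem:nonabelian}
If $T$ is nonabelian and $S\neq1$, then $G_u^{[2]}\leq X$ or $G_v^{[2]}\leq X$.
\end{lemma}
\begin{proof}
By (H1) and symmetry, we may assume that $S\neq Q_1$. Then $C_S(Q_1)$ is a nontrivial normal subgroup of $\overline B$ that meets $\overline{K_1}$ trivially, so it centralises $\overline{K_1}$. Applying (H2) to its preimage shows that $\overline{K_1}$ is $1$-central. The image of $G_v^{[2]}$ lies in $\overline{K_1}$ and is $P_2$-invariant, so it is trivial by Lemma~\ref{lem:central}.
\end{proof}

Write $\len(L)$ for the largest length of a strictly increasing sequence of subgroups of a finite group $L$, so that $\len(L)\leq\log|L|$.

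\begin{proposition}\label{prop:main}
Suppose that $T\cong\mathrm C_p$. Put $n_i=\min\{d_i,\len(L_i)\}$, $\sigma_i=\log|S:Q_i|$ and $\tau_i=n_i\sigma_i$. Then
\[
\log|S|\leq136\max\{d_2\tau_1^2,\,d_1\tau_2^2\}.
\]
\end{proposition}
\begin{proof}
If some $Q_i$ is trivial, then $\log|S|=\sigma_i\leq\tau_i^2$. We may thus assume that $Q_1$ and $Q_2$ are nontrivial. By (H1), $\tau_1$ and $\tau_2$ are not both zero.

If $D$ is $j$-central, then $D\cap Q_i$ has at most $d_i$ conjugates under $P_i$, and their intersection is trivial by Lemma~\ref{lem:central}. Let $m_i$ be the least positive integer such that, for every $j$-central $D$, some $m_i$ of these conjugates (with repetitions allowed) have trivial intersection. Then $m_i\leq d_i$. Put
\[
\mu=\max\{\tau_1/m_1,\tau_2/m_2\},\qquad\lambda=17\mu,
\]
and use this $\lambda$ to define volumes. We will bound $\Psi=\Psi(S)$.

\smallskip
\noindent\textsc{Claim 1.} If $R\unlhd B$ and $Y=\langle R^{P_i}\rangle$ is transitive, then $Y$ is generated by $n_i$ conjugates of $R$, with repetitions allowed.
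\smallskip

There are at most $d_i$ conjugates in all. Also, starting from $R$ and adding one conjugate at a time, we find at most $\len(L_i)$ conjugates generating a subgroup $Y_0$ with the same image in $L_i$ as $Y$. Then $P_i=BY_0$, so every conjugate of $R$ is a $Y_0$-conjugate, and $Y=Y_0$.~$_\blacksquare$

\smallskip
\noindent\textsc{Claim 2.} If $C$ is $i$-central, then $\log|Z(Q_h):Z(Q_h)\cap C|\geq m_i/2$ for some $h\in\{1,2\}$.
\smallskip

By Lemma~\ref{lem:central}, $Z(Q_j)\not\leq C$, so we can take $h=j$ if $m_i=1$. Suppose that $m_i\geq2$, and put $Z=Z(Q_i)$ and $z=\log|Z:Z\cap C|$. Let $D$ be $j$-central. Since $D\cap C=1$, we have $|D\cap Z|\leq2^z$. The $P_i$-conjugates of $D\cap Z$ have trivial intersection, so some set of at most $z+1$ of them already does. The corresponding conjugates of $D\cap Q_i$ intersect in a normal subgroup of the $p$-group $Q_i$ that meets $Z$ trivially, and this subgroup must be trivial. Hence $z\geq m_i-1\geq m_i/2$, and we take $h=i$.~$_\blacksquare$

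\smallskip
For a weighting $\F$ of $S$, put $\loss_i(\F)=\vol(\F)-\vol(\F|_{Q_i})$.

\smallskip
\noindent\textsc{Claim 3.} Let $\F$ be a $B$-invariant weighting of $S$ with $\ell=\loss_i(\F)>0$. There exist an $i$-central subgroup $C$ and a $B$-invariant weighting $\F'=(F',H')$ of $S$ such that $\loss_i(\F')=0$, $\vol(\F')\geq\vol(\F)-\ell$, and one of the following holds:
\begin{enumerate}
\item[(a)] $F'[\gamma]\leq C$, where $\gamma=\ell/(2\tau_i)\leq1$;
\item[(b)] $H'[\gamma]\leq C$, where $\gamma=\ell/(2\lambda\tau_i)\leq1$.
\end{enumerate}
\smallskip

Write $\F=(F,H)$, and let $\varepsilon$ and $\delta$ be the largest values of $w_F$ and $w_H$ on $S\setminus Q_i$. Then
\[
\ell=\int_0^1\bigl(\lambda\log|F_t:F_t\cap Q_i|+\log|H_t:H_t\cap Q_i|\bigr)\,dt\leq\sigma_i(\lambda\varepsilon+\delta).
\]
So $\delta\geq\ell/(2\sigma_i)$ or $\varepsilon\geq\ell/(2\lambda\sigma_i)$.

In the first case, let $R$ be the preimage of $H_\delta$ in $B$, let $Y=\langle R^{P_i}\rangle$ and let $C=C_{Q_i}(Y)$. By (H2), $C$ is $i$-central. By Claim~1, $Y=\langle R^{g_1},\ldots,R^{g_{n_i}}\rangle$ for some $g_s\in P_i$. By~\eqref{eq:commute}, $R^{g_s}$ centralises $(F[\delta]\cap Q_i)^{g_s}$. Applying Lemma~\ref{lem:average} to the weightings $(\F|_{Q_i})^{g_s}$, we obtain a weighting $(F',H')$ of $Q_i$, of volume $\vol(\F)-\ell$, with $F'[\delta/n_i]\leq C$. As $C$ is $P_i$-invariant, Lemma~\ref{lem:unique} lets us replace it by a $P_i$-invariant weighting that satisfies the same inclusion and has no smaller volume. The terms of this weighting are normal in $S$, and its extension to $S$ satisfies (a).

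In the second case, let $R$ be the preimage of $F_\varepsilon$. This centralises $H[\varepsilon]$, and the same argument gives $H'[\varepsilon/n_i]\leq C$, whence (b).~$_\blacksquare$

\smallskip
The optimal weighting of $Q_i$ has characteristic terms, so it extends to $S$. In particular, $\Psi(Q_i)\leq\Psi$. Let $\F_0=(F,H)$ be the optimal weighting of $S$, which is $B$-invariant. If $\loss_i(\F_0)=0$, then $H[1]\leq Q_i$ and, by uniqueness, $\F_0$ is the extension of the optimal weighting of $Q_i$. In that case $H[1]$ is $P_i$-invariant. Now $H[1]\neq1$ because $\Psi>0$, so (H1) gives an index $i_0$ with $\loss_{i_0}(\F_0)>0$.

Let the indices $i_0,i_1,\ldots$ alternate between $1$ and $2$. Put $\ell_s=\loss_{i_s}(\F_s)$, and obtain $\F_{s+1}$ from $\F_s$ by applying Claim~3 with $i=i_s$. Stop at the first $s$ for which $\ell_{s+1}\leq2\ell_s$. Until then the losses are positive and more than double at each step. They never exceed $\Psi$, so such an $s$ exists.

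Write $i=i_s$, $\ell=\ell_s$ and $\F'=\F_{s+1}$, and let $C$ and $\gamma$ come from the last application of Claim~3. Since $\ell_0+\cdots+\ell_s\leq2\ell$, we have $\vol(\F')\geq\Psi-2\ell$. As $\loss_i(\F')=0$ and $\loss_j(\F')\leq2\ell$, it follows that
\begin{equation}\label{eq:near}
\vol(\F'|_{Q_h})\geq\Psi-4\ell\qquad\text{for }h=1,2.
\end{equation}

Suppose that (a) holds. Choose $h$ as in Claim~2 and apply Lemma~\ref{lem:improve}(1) to $\F'|_{Q_h}$. By~\eqref{eq:near},
\[
\Psi-4\ell+\lambda\cdot\frac{\ell}{2\tau_i}\cdot\frac{m_i}{2}\leq\Psi.
\]
This gives $\lambda\leq16\tau_i/m_i\leq16\mu$, a contradiction.

Hence (b) holds. Some $m_j$ conjugates of $C\cap Q_j$ under $P_j$ have trivial intersection. Applying Lemma~\ref{lem:average} to the corresponding conjugates of $\F'|_{Q_j}$ gives a weighting $(F'',H'')$ of $Q_j$ with $H''[\gamma/m_j]=1$. By~\eqref{eq:near} and Lemma~\ref{lem:improve}(2), we have $\Psi-4\ell\leq(1-\gamma/m_j)\Psi$. Therefore
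\[
\log|S|\leq\Psi\leq\frac{4\ell m_j}{\gamma}=8\lambda\tau_im_j\leq136\mu^2m_1m_2.
\]
Finally, $\mu^2m_1m_2=\max\{m_2\tau_1^2/m_1,\,m_1\tau_2^2/m_2\}\leq\max\{d_2\tau_1^2,\,d_1\tau_2^2\}$.
\end{proof}

\section{Proof of Theorems~\ref{theo:sharp} and~\ref{theo:gap}}
To estimate $\tau_i$ for semiprimitive groups, we use three known results.
\begin{enumerate}
\item[(A)] A primitive group of degree $n$ has order at most $n^{1+\log n}$, or is one of four Mathieu groups, or lies between $\Alt(m)^r$ and $\Sym(m)\wr\Sym(r)$, where $n=\binom ms^r$ and $1\leq s<m$ \cite[Theorem~1.1]{Maroti}.
\item[(B)] For large $m$, a subgroup of index less than $\binom m6$ in $\Alt(m)$ lies between the pointwise and setwise stabilisers of a set of at most five points \cite[Theorem~5.2A]{DM}.
\item[(C)] $\len(\Sym(n))<3n/2$ \cite{CST}.
\end{enumerate}

\begin{lemma}\label{lem:small}
There is an absolute constant $c_1$ such that, if $L$ is semiprimitive of degree $d$ and $R=O_p(L_\omega)\neq1$, then $\len(L)\log|R|\leq c_1\sqrt d$ and $\log|L|\leq c_1d$.
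\end{lemma}
\begin{proof}
We may assume that $d$ is large. Let $\tilde L$ be the primitive group induced by $L$ on a system of maximal proper blocks, possibly singletons. The kernel is intransitive and hence semiregular. So it has order at most $d$, and we may regard $L_\omega$ as a subgroup of index at most $d$ in $\tilde L$.

Apply (A) to $\tilde L$, noting that $m^r\leq d$ in the third case. In the first two cases, and in the third if $m\leq d^{1/5}$, we have $\log|L|=O(d^{1/5}\log d)$, and both assertions follow.

In the remaining case, $r\leq4$ and $d<m^5<\binom m6$. Consider the faithful action of $\tilde L$ on $r$ blocks of $m$ points. Let $A$ be a direct factor $\Alt(m)$ of $\Alt(m)^r$. Since $|A:A\cap L_\omega|\leq d$, by (B) the group $A\cap L_\omega$ lies between the pointwise and setwise stabilisers in $A$ of a set $\Delta_A$ of at most five points of the corresponding block. This pointwise stabiliser is a nonabelian simple subnormal subgroup of $L_\omega$. It is therefore centralised by $R$, and so $R$ fixes each point of the block outside $\Delta_A$.

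It follows that $R\leq\prod_A\Sym(\Delta_A)$ and $|R|\leq120^4$. As $R\neq1$, some $\Delta_A$ has at least two points, whence $d\geq|A:A\cap L_\omega|\geq\binom m2$. Thus $\log|L|=O(\sqrt d\log d)$ and, by (C), $\len(L)\leq\log d+6m=O(\sqrt d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:gap}]
Assume that $G_u^{[2]}$ and $G_v^{[2]}$ are nontrivial. Use the notation of Section~\ref{sec:section}, with $X=1$ and with $T$ a composition factor of a minimal normal subgroup of $B$, so that $S\neq1$. Condition (H1) holds by faithfulness. In (H2), the image of $\langle R^{P_i}\rangle$ in $L_i$ is normal and not semiregular, so it is transitive. Thus Hypothesis~\ref{hyp} holds, and Lemma~\ref{lem:nonabelian} shows that $T\cong\mathrm C_p$ for some prime $p$.

Now $S/Q_i$ is isomorphic to a normal $p$-subgroup of a point-stabiliser of $L_i$. Lemma~\ref{lem:small} gives $\tau_i\leq c_1\sqrt{d_i}$, and Proposition~\ref{prop:main} gives
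\[
\log|S|\leq136c_1^2d_1d_2.
\]
By (H1) and symmetry, we may assume that $S\neq Q_1$. Then $\log|L_1|\leq c_1d_1$, again by Lemma~\ref{lem:small}.

As in~\cite{SpigaTW}, the group $N=G_v^{[2]}$ is now a $p$-group. Indeed, $[K_1,S]\leq Q_1$, so the transitive group $Y=\langle S^{P_1}\rangle$ centralises $K_1/Q_1$. Hence $Y$ normalises $NQ_1$, and therefore also $O^p(NQ_1)=O^p(N)$. So $O^p(N)$ is normal in $P_1=BY$ and in $P_2$, and is trivial. Thus $N\leq S$. Since $G_v^{[1]}/N$ embeds in $L_1^{d_2}$, we conclude that $\log|G_v^{[1]}|\leq(c_1+136c_1^2)d_1d_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:sharp}]
Take $c\geq1$ and $x$ as in Theorem~\ref{theo:gap}, and choose $d_0$ so that $(d-1)!>c^{2d}$ for all $d\geq d_0$. If $|G_x^{[1]}|\leq c^{kd}$ then, as $k\leq2(k-1)$,
\[
|G_{uv}|\leq(d-1)!\,c^{2d(k-1)}<((d-1)!)^k.
\]
Otherwise $G_x^{[2]}=1$, and $G_x$ acts faithfully on the paths of length two starting at $x$. If $x$ has valency $k$, then $G_x$ embeds in $\Sym(d-1)\wr\Sym(k)$, and both assertions follow from $|G_x|=k|G_{uv}|$. If $x$ has valency $d>k$, then
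\[
|G_{uv}|\leq(d-1)!\,((k-1)!)^d<(k-1)!\,((d-1)!)^k,
\]
because $(n!)^{1/n}$ is strictly increasing in $n$.
\end{proof}

\section{Proof of Theorem~\ref{theo:factors}}
\begin{proof}[Proof of part (2)]
Call a finite group \emph{$T$-free} if it has no composition factor isomorphic to $T$. For a finite group $A$, let $\rho(A)$ be its largest $T$-free normal subgroup, and let $\kappa(A)$ be its smallest normal subgroup with $T$-free quotient. If $N\unlhd A$, then $\rho(N)=N\cap\rho(A)$. If moreover $A/N$ is $T$-free, then $\kappa(N)=\kappa(A)$.

Use the notation of Section~\ref{sec:section} with $X=\rho(B)$. This is permitted because $X\cap K_i=\rho(K_i)\unlhd P_i$. Since $\rho(\overline B)=1$, every minimal normal subgroup of $\overline B$ lies in $S$.

To verify (H1), let $R$ be the preimage in $B$ of a subgroup that is $P_i$-invariant for both $i$. Then $R=X(R\cap K_i)$ and $R\cap K_i\unlhd P_i$. Hence $\kappa(R)=\kappa(R\cap K_i)$ is normal in both $P_1$ and $P_2$, and is trivial. So $R$ is a $T$-free normal subgroup of $B$, and $\overline R=1$.

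Next let $R$ be as in (H2). The image of $R$ in $L_i$ is normal in a point-stabiliser $(L_i)_\omega$. It maps onto $\overline R\,\overline{K_i}/\overline{K_i}$, so it has $T$ as a composition factor. If $K$ is its normal closure in $L_i$, then $T$ is a composition factor of $K_\omega$. As $T\notin\mathcal S(L_i)$, the group $K$ is transitive. Thus Hypothesis~\ref{hyp} holds.

It suffices to show that $X$ contains $G_u^{[137d^5]}$ and $G_v^{[137d^5]}$. If $S=1$ then $X=B$. If $S\neq1$ and $T$ is nonabelian, then Lemma~\ref{lem:nonabelian} shows that $X$ contains $G_u^{[3]}$ and $G_v^{[3]}$.

Suppose that $T\cong\mathrm C_p$. Since $|S:Q_i|$ is a power of $p$ dividing $d!$, we have $\sigma_i\leq d\log p/(p-1)\leq d$. So $\tau_i\leq d^2$, and Proposition~\ref{prop:main} gives $\log|S|\leq136d^5$. Consider the descending sequence
\[
N_1=G_u^{[1]},\quad N_2=G_v^{[2]},\quad N_3=G_u^{[3]},\quad\ldots
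\]
of normal subgroups of $B$. The groups $S\cap\overline{N_r}$ are alternately $P_1$-invariant and $P_2$-invariant. By (H1), they decrease strictly until they become trivial. Hence, for $r=136d^5+1$, the group $\overline{N_r}$ contains no minimal normal subgroup of $\overline B$, and $N_r\leq X$. Both $G_u^{[r+1]}$ and $G_v^{[r+1]}$ lie in $N_r$, which completes the proof.
\end{proof}

For part (1), we combine a wreath extension with an exchange of coordinates, following the idea of~\cite[Section~4]{PSV} and~\cite[Section~3]{MSV}. By~\cite[Lemma~2.1]{MSV}, if finite groups $A_1$ and $A_2$ form a faithful amalgam over $A_0$, and $A_i$ induces $L_i$ on the cosets of $A_0$, then there is a finite locally $[L_1,L_2]$ pair with $G_{uv}\cong A_0$.

\begin{proof}[Proof of part (1)]
Let $M_i$ be a point-stabiliser in $L_i$. We may assume that $T$ is a composition factor of $K\cap M_1$, where $K$ is an intransitive normal subgroup of $L_1$. Inside $L_1\times L_2$, put
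\[
D_0=M_1\times M_2,\quad D_1=L_1\times M_2,\quad D_2=M_1\times L_2,\quad N=(K\cap M_1)\times1.
\]
Let $x\mapsto x^*$ be the natural map onto $(L_1/K)\times L_2$. Then $D_0^*\cong D_0/N$ is a proper subgroup of $D_1^*$ and of $D_2^*$. The free product of $D_1^*$ and $D_2^*$ amalgamated over $D_0^*$ is therefore infinite, and it is residually finite by~\cite[Theorem~2]{Baumslag}. So it has arbitrarily large finite quotients $J$ in which $D_1^*$ and $D_2^*$ embed.

Let $\Omega$ be the set of right cosets of $D_0^*$ in $J$, and let $o$ be the trivial coset. Choose representatives $t_\omega$ with $t_o=1$. Embed $J$ in $D_0^*\wr\Sym(\Omega)$ by sending $g$ to the element with permutation $\omega\mapsto\omega g$ and coordinates $t_\omega gt_{\omega g}^{-1}$. Let $W$ be the preimage of $J$ in $D_0\wr\Sym(\Omega)$. The natural surjection $\pi:W\to J$ has kernel $N^\Omega$. Define
\[
A_h=\{(w,x)\in W\times D_h\mid\pi(w)=x^*\}\qquad(h=0,1,2).
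\]
For $i=1,2$, the projection $A_i\to D_i$ is surjective and $A_0$ is the preimage of $D_0$. So $A_i$ induces $L_i$ on the cosets of $A_0$.

If $(w,x)\in A_0$, then $w$ fixes $o$, and its coordinate $w_o$ satisfies $w_o^*=x^*$. The $o$-coordinate is a direct factor of the stabiliser of $o$ in $D_0\wr\Sym(\Omega)$. Hence exchanging $w_o$ and $x$ defines an automorphism $\iota$ of $A_0$. Form an amalgam by identifying $a\in A_0\leq A_1$ with $a^\iota\in A_0\leq A_2$. As $N^\Omega\times1\unlhd A_0$, the multiplicity of $T$ in $A_0$ is at least $|\Omega|$, which can be made arbitrarily large. It remains to prove faithfulness.

Suppose that $Z\leq A_0$, $Z\unlhd A_1$ and $Z^\iota\unlhd A_2$, and let $(w,x)\in Z$. Considering the cores of $D_0$ in $D_1$ and $D_2$, we see that $x\in1\times M_2$ and $w_o\in M_1\times1$. Since $x^*=w_o^*$, we get $x=1$. Thus $Z\leq N^\Omega\times1$. Let
\[
\Delta=\{\omega\in\Omega\mid w_\omega=1\text{ for all }(w,1)\in Z\}.
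\]
The corresponding set for $Z^\iota$ is $\Delta\cup\{o\}$. By normality, $\Delta$ is $D_1^*$-invariant and $\Delta\cup\{o\}$ is $D_2^*$-invariant.

Consider the bipartite multigraph in which each left coset $gD_0^*$ in $J$ is an edge joining $gD_1^*$ to $gD_2^*$. It is finite and edge-transitive with valencies at least two, so the edge $D_0^*$ lies on a cycle. The other edges of this cycle give $g_1,\ldots,g_n\in J\setminus D_0^*$ with
\[
g_1\in D_2^*,\qquad g_{s+1}\in g_sD_1^*\cup g_sD_2^*\quad(1\leq s<n),\qquad g_n\in D_1^*.
\]
Since $og_s\neq o$, induction gives $og_s\in\Delta$ for all $s$. Then $o=(og_n)g_n^{-1}\in\Delta$. So $\Delta$ is nonempty and invariant under $\langle D_1^*,D_2^*\rangle=J$. Hence $\Delta=\Omega$ and $Z=1$.
\end{proof}

\end{document}
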